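\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,dsfont,mathtools,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathds{R}}
\newcommand{\one}{\mathds{1}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\form}{\mathfrak{a}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title[Isometries and the fractional $p$-Calder\'on problem]{Isometries and the Calder\'on Problem for the Fractional $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
	For $p \neq 2$ we show that the exterior Dirichlet-to-Neumann map of the
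	fractional $p$-Laplacian, known on an arbitrarily small open set, determines
	a bounded measurable conductivity, a potential, and the domain, in every dimension.
	General measurable kernels are determined up to a bi-Lipschitz change of variables
	under a completeness condition, which cannot be omitted.
	The proof turns equality of the measurements into a linear isometry between
	Sobolev spaces and identifies this isometry as a composition operator.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega \subset \R^N$ be bounded and open, and let $\E$ be an energy defined for functions on $\R^N$.
To a function $f$ given outside $\Omega$ one can assign the least energy $Q(f)$ of its
extensions to $\Omega$. If $\E$ is the $p$-th power of a norm, then $Q$ is the $p$-th power
of a quotient norm, and its derivative is, up to the factor $p$, the \emph{Dirichlet-to-Neumann map}.
We are concerned with the energies
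\begin{equation}\label{eq:energy}
	\E(u) \coloneqq \frac12 \int_{\R^N}\int_{\R^N} K(x,y) \, |u(x)-u(y)|^p \dd x \dd y + \int_\Omega V |u|^p,
\end{equation}
where $K(x,y)$ is comparable to $|x-y|^{-N-sp}$ and $0<s<1$. Their Euler--Lagrange operators are
fractional $p$-Laplacians with measurable coefficients. The model case is
\begin{equation}\label{eq:conductivity}
	K(x,y) = \gamma(x)\gamma(y) \, |x-y|^{-N-sp},
\end{equation}
and we then call $\gamma$ the \emph{conductivity}.

Calder\'on's problem~\cite{Cal80} asks whether the Dirichlet-to-Neumann map determines the coefficients.
For the local $p$-Laplacian it was posed by Mikko Salo and Xiao Zhong~\cite{SZ12}, who recovered
the conductivity on the boundary. C\u{a}t\u{a}lin C\^arstea and Ali Feizmohammadi~\cite{CF24} proved
interior uniqueness for smooth conductivities in the plane and for certain analytic
conductivities in higher dimensions.

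The nonlocal theory for $p=2$ begins with Tuhin Ghosh, Mikko Salo and Gunther Uhlmann~\cite{GSU20},
who determined the potential $V$ from measurements on arbitrary open subsets of the exterior.
Kernels of the form~\eqref{eq:conductivity} were treated by Giovanni Covi~\cite{Cov20} and
subsequently in~\cite{CRZ22}. Jesse Railo and Philipp Zimmermann~\cite{RZ23} showed that the conductivity is
no longer determined if sources and receivers are placed in disjoint sets.
These results depend on linearity, through Alessandrini's identity and the Liouville transformation.

For $p \neq 2$ the problem was taken up by Manas Kar, Yi-Hsuan Lin and Philipp Zimmermann~\cite{KLZ24},
whose article is the closest to ours. Under a local regularity assumption they reconstruct the
coefficient on the diagonal over the set where the measurements are made, and they deduce
global uniqueness for real-analytic coefficients. As far as we know, it has remained open whether
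a conductivity that is not analytic is determined inside $\Omega$.

In this article we answer that question for all $p \neq 2$, all $s$ and all $N$, without
any regularity of the coefficients or of the domain. Measurements on one open set $W$
determine $\gamma$ on the whole space, and at the same time $V$ and $\Omega$.
More generally, we allow $K$ to be an arbitrary measurable function of both variables.
The only additional assumption is that the linear integral operator with kernel $K|_{W \times \Omega}$
is injective, which is automatic for~\eqref{eq:conductivity}.
Two such energies have the same Dirichlet-to-Neumann map if and only if they differ by a
bi-Lipschitz change of variables in $\Omega$. In contrast to~\cite{RZ23},
we also obtain uniqueness of the conductivity for disjoint sets of sources and receivers.

Our strategy is taken from Markus Biegert and Robin Nittka~\cite{BN11}, who studied isometries between
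the spaces $W^{1,p}(\Omega)$. They add the identities for $v$ and $-v$ and use Clarkson's inequality,
as in John Lamperti's theorem~\cite{Lam58}, to show that an order bounded isometry is a weighted
composition operator. Then they differentiate the norm to identify the weight and the underlying map.
In the inverse problem no linear operator is given, since solutions depend nonlinearly on their data.
The new step is to produce one. Exterior data that are very large on very small sets act on the interior as
\emph{linear} sources, so that the measurements determine a dual norm and hence an isometry.
Data of moderate size then take over the role played in~\cite{BN11} by the $L^p$-part of the norm.
Testing such an isometry against the functions $t \mapsto |a-t|^p$ is an idea from the equimeasurability
theorem of Plotkin and Rudin, see~\cite{Rud76}, but we do not need that theorem, and even integers $p \ge 4$
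are not exceptional here.

Here is the plan.
Section~\ref{sec:pre} fixes the notation and contains a uniqueness lemma for Riesz kernels.
In Section~\ref{sec:data} we study oscillating and concentrating exterior data.
In Section~\ref{sec:iso} we construct the isometry $T$, show that $Tv = v \circ \xi$, and prove that
\[
	K_2(x,y) = K_1(\xi(x),\xi(y)) \, |\det \xi'(x)| \, |\det \xi'(y)|.
\]
The outcome is Theorem~\ref{thm:main}.
Section~\ref{sec:coincide} gives a condition under which $\xi$ is the identity, and examples
showing that neither $p \neq 2$ nor the injectivity assumption can be dropped.
The results on conductivities are Theorems~\ref{thm:cond} and~\ref{thm:disjoint} in Section~\ref{sec:app}.

\section{Preliminaries and Notation}\label{sec:pre}

We fix $N \ge 1$, $s \in (0,1)$ and $p \in (1,\infty)$, and we put $\alpha \coloneqq N+sp$,
$p' \coloneqq p/(p-1)$ and $\psi(t) \coloneqq |t|^{p-2}t$.
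Functions are real-valued, and identities between measurable functions hold almost everywhere.
We write $\D(O)$ for the test functions on an open set $O$.

\begin{definition}
	A \emph{medium} is a triple $(\Omega,K,V)$, where $\Omega \subset \R^N$ is non-empty, bounded and open,
	$0 \le V \in L^\infty(\Omega)$, and $K$ is a symmetric measurable function on $\R^N \times \R^N$ such that
	$\lambda \le |x-y|^\alpha K(x,y) \le \lambda^{-1}$ for some $\lambda > 0$.
	A \emph{window} is a non-empty bounded open set $W$ with $\overline{W} \cap \overline{\Omega} = \emptyset$.
\end{definition}

Let a medium and a window be given. We set $U \coloneqq \Omega \cup W$ and $V \coloneqq 0$ on $W$.
If $u$ vanishes outside $U$, then
\begin{equation}\label{eq:killing}
	\E(u) = \frac12 \int_U\int_U K(x,y) \, |u(x)-u(y)|^p + \int_U k \, |u|^p,
\end{equation}
where
\[
	k(x) \coloneqq V(x) + \int_{\R^N \setminus U} K(x,z) \dd z.
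\]
The function $k$ is locally bounded on $U$ and bounded below by a positive constant.
On $W \times \Omega$ the kernel lies between two positive constants. Hence
\[
	Lv(x) \coloneqq \int_\Omega K(x,y) v(y) \dd y
	\qquad\text{and}\qquad
	L^*\phi(y) \coloneqq \int_W K(x,y) \phi(x) \dd x
\]
define bounded operators $L\colon L^1(\Omega) \to L^\infty(W)$ and $L^*\colon L^1(W) \to L^\infty(\Omega)$,
and $m \coloneqq L^*\one$ lies between two positive constants.

Let $X$ be the closure of $\D(\Omega)$ in $W^{s,p}(\R^N)$. For $v \in X$ we have
\begin{equation}\label{eq:Ecirc}
	\E(v) = \E^\circ(v) + \int_\Omega m |v|^p,
\end{equation}
where
\[
	\E^\circ(v) \coloneqq \frac12 \int_\Omega\int_\Omega K(y,y') \, |v(y)-v(y')|^p + \int_\Omega k |v|^p.
\]
The bounds on $k$ and $m$ show that $\E^\circ$ is strictly convex, that $\E^\circ \ge c_0 \E$ on $X$ for some $c_0 > 0$, and that
$\|v\| \coloneqq \E(v)^{1/p}$ is an equivalent norm on $X$. We always use this norm, and we denote its dual by $\|\cdot\|_*$.
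The embedding $X \subset L^p(\Omega)$ has dense range and is compact~\cite[Theorem~7.1]{DPV12}.
We regard $L^{p'}(\Omega)$ as a dense subspace of $X^*$.

The G\^ateaux derivative of $\E$ at $u$ is $p \, \form(u,\cdot)$, where
\[
	\form(u,w) \coloneqq \frac12 \iint K(x,y) \, \psi\bigl(u(x)-u(y)\bigr) \bigl(w(x)-w(y)\bigr) + \int_\Omega V \psi(u) w.
\]
Being isometric to a closed subspace of an $L^p$-space, $X$ is uniformly convex and uniformly smooth.
Thus its duality map $Av \coloneqq \form(v,\cdot)$ is a homeomorphism from $X$ onto $X^*$. For $h \in X^*$,
\begin{equation}\label{eq:dual}
	\min_{v \in X} \bigl( \E(v) - p \langle h,v \rangle \bigr) = -(p-1) \|h\|_*^{p'},
\end{equation}
and $A^{-1}h$ is the only minimizer.

For $f \in \D(W)$ let $v_f$ be the unique minimizer of $v \mapsto \E(f+v)$ on $X$.
Then $f+v_f$ is the weak solution of the exterior value problem, i.e., $\form(f+v_f,\cdot)=0$ on $X$.
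The Dirichlet-to-Neumann map and the minimal energy are
\[
	\Lambda(f,g) \coloneqq \form(f+v_f,g) \quad \bigl(g \in \D(\R^N \setminus \overline{\Omega})\bigr),
	\qquad Q(f) \coloneqq \E(f+v_f).
\]

\begin{lemma}\label{lem:DN}
	The restriction of $\Lambda$ to $\D(W) \times \D(W)$ and the function $Q$ determine each other.
\end{lemma}
\begin{proof}
	Since $\form(f+v_f,v_f)=0$, we have $Q(f) = \Lambda(f,f)$.
	The convex function $t \mapsto Q(f+tg)$ lies below the differentiable function
	$t \mapsto \E(f+v_f+tg)$ and agrees with it at $0$. So it is differentiable at $0$, with derivative $p\,\Lambda(f,g)$.
\end{proof}

The interaction of disjoint functions is described by
\[
	b(a,t) \coloneqq |a-t|^p - |a|^p - |t|^p
	\qquad\text{and}\qquad
	c(a,t) \coloneqq \frac{b(a,t) + b(-a,t)}{2}.
\]
Both vanish if $at=0$. By the scalar case of Clarkson's inequality~\cite[\S 2]{Lam58},
\begin{equation}\label{eq:clarkson}
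	(p-2) \, c(a,t) > 0 \qquad \text{if } p \neq 2 \text{ and } at \neq 0.
\end{equation}
If $u,w \in W^{s,p}(\R^N)$ satisfy $uw=0$, then a comparison of the integrands gives
\begin{equation}\label{eq:split}
	\E(u+w) = \E(u) + \E(w) + \iint K(x,y) \, b\bigl(u(x),w(y)\bigr) \dd x \dd y.
\end{equation}
For $f \in L^p(W)$ and $v \in L^p(\Omega)$ we put
\[
	B(f,v) \coloneqq \int_W \int_\Omega K(x,y) \, b\bigl(f(x),v(y)\bigr) \dd y \dd x.
\]
By H\"older's inequality, $B$ is Lipschitz continuous on bounded subsets of $L^p(W) \times L^p(\Omega)$.
According to~\eqref{eq:split}, for $f \in \D(W)$,
\begin{equation}\label{eq:R}
	Q(f) = \E(f) + R(f), \qquad \text{where } R(f) \coloneqq \min_{v \in X} \bigl( \E(v) + B(f,v) \bigr).
\end{equation}

\begin{definition}
	The medium is \emph{complete} with respect to $W$ if $L$ is injective on $L^1(\Omega)$.
	It is \emph{separated} with respect to $W$ if
	\[
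		K(x,y) = \gamma(x)\tilde\gamma(y) \, |x-y|^{-\alpha} \qquad \text{on } W \times \Omega
	\]
	for measurable functions $\gamma$ and $\tilde\gamma$ that lie between two positive constants.
\end{definition}

Neither condition restricts $K$ on $\Omega \times \Omega$.
For a complete medium, the Hahn--Banach theorem shows that $L^*L^\infty(W)$ is dense in $L^{p'}(\Omega)$ and hence in $X^*$.

The next lemma is a version of the antilocality of Riesz kernels, which goes back to M.~Riesz~\cite{Rie38},
see also~\cite{GSU20,IM20}. We include a proof that covers every $\alpha > N$.

\begin{lemma}\label{lem:riesz}
	Let $u \in L^1(\R^N) + L^\infty(\R^N)$ vanish on a non-empty open set $O$. If
	$\int u(z) |x-z|^{-\alpha} \dd z = 0$ for almost all $x \in O$, then $u=0$.
\end{lemma}
\begin{proof}
	The integral is a smooth function of $x \in O$, so it vanishes on all of $O$. Since
	$\Delta |x|^{-\beta} = \beta(\beta+2-N) |x|^{-\beta-2}$ and the constant is non-zero for $\beta \ge \alpha$, we obtain
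	\[
		\int u(z) \, |x-z|^{-\alpha} P\bigl(|x-z|^{-2}\bigr) \dd z = 0
	\]
	for $x \in O$ and all polynomials $P$. For fixed $x$ the argument of $P$ stays in a compact interval $[0,r]$ where $u \neq 0$.
	By the Weierstrass theorem we may therefore take $P(t) = t^{-\alpha/2} \mathrm{e}^{-1/t}$.
	So the real-analytic function $u * \mathrm{e}^{-|\cdot|^2}$ vanishes on $O$, hence everywhere.
	Taking Fourier transforms gives $u=0$.
\end{proof}

\begin{corollary}\label{cor:sep}
	Every separated medium is complete.
\end{corollary}
\begin{proof}
	If $Lv=0$, apply Lemma~\ref{lem:riesz} to $\tilde\gamma v$ and $O \coloneqq W$.
\end{proof}

\section{Oscillating and Concentrating Exterior Data}\label{sec:data}

By~\eqref{eq:R} the exterior datum acts on the interior through the functional $B(f,\cdot)$.
We need certain limits of these functionals. Let us call
\[
	G(v) = \sum_{j=1}^n \theta_j B(f_j,v) - p \langle L^*\phi, v \rangle
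\]
a \emph{perturbation} if $\theta_j \ge 0$, $\sum_j \theta_j \le 1$ and $f_j,\phi \in L^\infty(W)$.
Its \emph{source} is $\sigma \coloneqq \phi + \sum_j \theta_j \psi(f_j)$.
The function $t \mapsto b(a,t) + |t|^p$ is convex and bounded below by $-p\psi(a)t$.
Thus it follows from~\eqref{eq:Ecirc} that $\E+G$ is strictly convex and that
\begin{equation}\label{eq:coercive}
	\E(v) + G(v) \ge c_0 \|v\|^p - p \langle L^*\sigma, v \rangle \qquad (v \in X).
\end{equation}
In particular $\E+G$ has a unique minimizer $v_G$. We write $R(G)$ for the minimum.
Note that $R(G) \le 0$ because $G(0)=0$.

\begin{lemma}\label{lem:stable}
	Let $G_n$ be perturbations whose sources are bounded in $L^\infty(W)$, and assume that $G_n$ converges
	to a perturbation $G$ uniformly on bounded subsets of $X$.
	Then $R(G_n) \to R(G)$, and $v_{G_n} \to v_G$ in $X$.
\end{lemma}
\begin{proof}
	By~\eqref{eq:coercive} the minimizers $v_n \coloneqq v_{G_n}$ are bounded. Uniform convergence on a ball
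	that contains them and $v_G$ gives $R(G_n) \to R(G)$ and $\E(v_n)+G(v_n) \to R(G)$.
	Every subsequence has a further subsequence that converges to some $v$ weakly in $X$ and strongly in $L^p(\Omega)$.
	Along it $G(v_n) \to G(v)$. Lower semicontinuity of $\E$ now gives $v = v_G$ and $\|v_n\| \to \|v_G\|$,
	and uniform convexity gives $v_n \to v_G$.
\end{proof}

From now on we consider two media $(\Omega_i,K_i,V_i)$, $i=1,2$, with a common window $W$.
All objects associated with them carry the index $i$.

\begin{proposition}\label{prop:concentrate}
	Let $\phi,g \in L^\infty(W)$ and $0 \le \eps < 1$, and put
	\begin{equation}\label{eq:G}
		G^i_{\phi,g,\eps}(v) \coloneqq \eps B_i(g,v) - p \langle L_i^*\phi, v \rangle.
	\end{equation}
	There is a sequence $(f_n)$ in $\D(W)$ such that, for both $i=1$ and $i=2$, the functions $v^i_{f_n}$ converge in $X_i$
	to the minimizer of $\E_i + G^i_{\phi,g,\eps}$, and $R_i(f_n) \to R_i(G^i_{\phi,g,\eps})$.
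\end{proposition}
\begin{proof}
	A choice of the $\theta_j$, the $f_j$ and $\phi$ defines a perturbation $G^i$ in each medium.
	Call this choice \emph{attainable} if $(v_{G^1},v_{G^2},R_1(G^1),R_2(G^2))$ lies in the closure of
	\[
		\bigl\{ (v^1_f, v^2_f, R_1(f), R_2(f)) : f \in \D(W) \bigr\} \subset X_1 \times X_2 \times \R^2.
	\]
	Attainability is preserved by limits that satisfy the hypotheses of Lemma~\ref{lem:stable} in both media.
	We pass to such a limit three times and omit the index $i$.

	First, every $f \in L^\infty(W)$ is the limit in $L^p(W)$ of uniformly bounded test functions.
	So $B(f,\cdot)$ is attainable.

	Next let $f,g \in L^\infty(W)$, $\theta \ge 0$ and $\theta + \eps \le 1$. Let $\chi$ and $\tilde\chi$ be the $1$-periodic extensions
	of the indicator functions of $[0,\theta)$ and $[\theta,\theta+\eps)$, and put
	\[
		f^{(n)}(x) \coloneqq \chi(nx_1) f(x) + \tilde\chi(nx_1) g(x).
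	\]
	Since $\chi(nx_1) \to \theta$ and $\tilde\chi(nx_1) \to \eps$ weak$^*$ in $L^\infty(W)$, we have
	$B(f^{(n)},v) \to \theta B(f,v) + \eps B(g,v)$ for every $v \in L^p(\Omega)$.
	The functionals $B(f^{(n)},\cdot)$ are equicontinuous on bounded subsets of $L^p(\Omega)$, and bounded subsets of $X$ are
	relatively compact in $L^p(\Omega)$. So the convergence is uniform on the latter, and
	$\theta B(f,\cdot) + \eps B(g,\cdot)$ is attainable.

	Finally let $h \coloneqq \psi^{-1}(\phi)$, and choose $f \coloneqq Mh$ and $\theta \coloneqq M^{1-p}$ with $M$ large.
	The source is $\phi + \eps\psi(g)$, independently of $M$. Moreover,
	\[
		M^{1-p} \, b(Ma,t) = -p \int_0^1 \psi\Bigl(a - \frac{rt}{M}\Bigr) \, t \dd r - M^{1-p} |t|^p.
	\]
	For $|a| \le \|h\|_\infty$ the difference $|\psi(a-\tau)-\psi(a)|$ is at most $C|\tau|^{p-1}$ if $p \le 2$,
	and at most $C(|\tau|+|\tau|^{p-1})$ if $p>2$. In both cases
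	\[
		\bigl| M^{1-p} \, b(Ma,t) + p\psi(a)t \bigr| \le C \bigl( M^{1-p} + M^{-1} \bigr) \bigl( 1+|t|^p \bigr).
	\]
	Hence $M^{1-p} B(Mh,v) \to -p \langle L^*\phi,v \rangle$ as $M \to \infty$, uniformly on bounded subsets of $X$.
\end{proof}

The measurements yield $Q$, whereas Proposition~\ref{prop:concentrate} concerns $R$.
To separate the two terms in~\eqref{eq:R} we use data that oscillate symmetrically.
The interior does not react to them, but by Clarkson's inequality they still interact with each other.

\begin{proposition}\label{prop:window}
	Let $p \neq 2$ and $Q_1 = Q_2$ on $\D(W)$. Then $R_1 = R_2$ on $\D(W)$,
	$K_1 = K_2$ on $W \times W$, and $k_1 + L_1\one = k_2 + L_2\one$ on $W$.
\end{proposition}
\begin{proof}
	Put $D \coloneqq \E_1 - \E_2$ on $\D(W)$, so that $D = R_2 - R_1$.
	For $f \in \D(W)$ write $f_n(x) \coloneqq f(x) \sin(nx_1)$.
	The periodic function $\psi \circ \sin$ has mean zero, so $\psi(f_n) \to 0$ weak$^*$ in $L^\infty(W)$.
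	Thus $L_i^*\psi(f_n) \to 0$ pointwise and boundedly, hence in $X_i^*$. By~\eqref{eq:coercive},
	\[
		0 \ge R_i(f_n) \ge -C \|L_i^*\psi(f_n)\|_*^{p'} \to 0.
	\]
	This shows that $D(f_n) \to 0$ for every $f \in \D(W)$.

	Let $f,g \in \D(W)$ have disjoint supports. By~\eqref{eq:split},
	\[
		\iint (K_1-K_2)(x,y) \, b\bigl(f_n(x),g_n(y)\bigr) = D(f_n+g_n) - D(f_n) - D(g_n) \to 0.
	\]
	The kernels are bounded on the product of the supports. By the Riemann--Lebesgue lemma
	the left hand side converges to $\iint (K_1-K_2)(x,y) \, \beta(f(x),g(y))$, where
	\[
		\beta(a,t) \coloneqq \frac{1}{4\pi^2} \int_0^{2\pi}\int_0^{2\pi} b(a\sin\vartheta, t\sin\vartheta') \dd\vartheta \dd\vartheta'.
	\]
	Substituting $-\vartheta$ for $\vartheta$ we see that $b$ may be replaced by $c$ in this formula.
	So $\beta(1,1) \neq 0$ by~\eqref{eq:clarkson}, while $\beta(a,t)=0$ if $at=0$.
	Let $f$ and $g$ increase to the indicator functions of open cubes $C$ and $C'$ whose closures are disjoint and contained in $W$.
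	We obtain $\int_C \int_{C'} (K_1-K_2) = 0$, and hence $K_1=K_2$ on $W \times W$.

	Consequently $D(f) = \int_W (\kappa_1-\kappa_2) |f|^p$, where $\kappa_i \coloneqq k_i + L_i\one$.
	Therefore $D(f_n)$ converges to a positive multiple of $D(f)$. So $D=0$, which gives the remaining claims.
\end{proof}

\section{Isometries Induced by the Measurements}\label{sec:iso}

Up to Theorem~\ref{thm:main} we work under the following three assumptions:
\begin{enumerate}[(H1)]
\item $p \neq 2$;
\item $\Lambda_1(f,g) = \Lambda_2(f,g)$ for all $f,g \in \D(W)$;
\item both media are complete with respect to $W$.
\end{enumerate}
By Lemma~\ref{lem:DN} and Propositions~\ref{prop:concentrate} and~\ref{prop:window}, they imply that
\begin{equation}\label{eq:equalR}
	R_1(G^1_{\phi,g,\eps}) = R_2(G^2_{\phi,g,\eps}) \qquad \text{for all } \phi,g \in L^\infty(W) \text{ and } 0 \le \eps < 1.
\end{equation}
The value of this identity at $\eps=0$ produces an isometry, and its derivative at $\eps=0$ identifies it.

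\begin{proposition}\label{prop:iso}
	There is a surjective linear isometry $T\colon X_1 \to X_2$ such that
	\begin{equation}\label{eq:linear}
		L_2 Tv = L_1 v
	\end{equation}
	and
	\begin{equation}\label{eq:Binv}
		B_2(g,Tv) = B_1(g,v)
	\end{equation}
	for all $v \in X_1$ and $g \in L^\infty(W)$.
\end{proposition}
\begin{proof}
	By~\eqref{eq:dual}, the case $\eps=0$ of~\eqref{eq:equalR} says that $\|L_1^*\phi\|_* = \|L_2^*\phi\|_*$ for all $\phi \in L^\infty(W)$.
	By (H3) the functionals $L_i^*\phi$ are dense in $X_i^*$. So $L_2^*\phi \mapsto L_1^*\phi$ is well-defined and extends to a
	surjective linear isometry from $X_2^*$ to $X_1^*$. Let $T\colon X_1 \to X_2$ be its adjoint. Then
	$\langle L_2^*\phi,Tv \rangle = \langle L_1^*\phi,v \rangle$ for all $\phi$, which is~\eqref{eq:linear}.

	Fix $\phi$ and $g$. Let $v^i_\eps$ be the minimizer of $\E_i + G^i_{\phi,g,\eps}$, and let $r(\eps)$ be the common minimum.
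	For $\eps=0$ the operator $T$ carries the first of these functionals into the second. Hence $Tv^1_0 = v^2_0$.
	For $\eps>0$, inserting $v^i_\eps$ and $v^i_0$ into each other's functionals gives
	\[
		B_i(g,v^i_\eps) \le \frac{r(\eps)-r(0)}{\eps} \le B_i(g,v^i_0).
	\]
	By Lemma~\ref{lem:stable}, $v^i_\eps \to v^i_0$ as $\eps \to 0$. So the difference quotient converges to $B_i(g,v^i_0)$ for both $i$.
	This proves~\eqref{eq:Binv} for $v = v^1_0 = A_1^{-1}L_1^*\phi$.
	These functions are dense in $X_1$ because $A_1$ is a homeomorphism, and~\eqref{eq:Binv} follows by continuity.
\end{proof}

\begin{lemma}\label{lem:power}
	Let $q \coloneqq \min\{p,2\}$. Then $L_2 |Tv|^q = L_1 |v|^q$ for all $v \in X_1$.
\end{lemma}
\begin{proof}
	Let $a>0$, and let $E \subset W$ be measurable. We add the identities~\eqref{eq:Binv} for $g = a\one_E$ and $g = -a\one_E$.
	Since $E$ is arbitrary,
	\begin{equation}\label{eq:cinv}
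		L_2 \, c(a,Tv) = L_1 \, c(a,v).
	\end{equation}
	Recall that $c(a,t) + |t|^p = \frac12(|a-t|^p + |a+t|^p) - |a|^p$.
	If $p<2$, this expression lies between $0$ and $|t|^p$ by convexity and~\eqref{eq:clarkson}, and it tends to $0$ as $a \to \infty$.
	So $c(a,t) \to -|t|^p$, and $|c(a,t)| \le |t|^p$.
	If $p>2$, then Taylor's formula gives $a^{2-p} c(a,t) \to \frac12 p(p-1) t^2$, and $|a^{2-p}c(a,t)| \le C(t^2+|t|^p)$ for $a \ge 1$.
	In either case the claim follows from~\eqref{eq:cinv} by dominated convergence.
\end{proof}

In the next proof we use von Neumann's theorem~\cite[\S 9.5]{Bog07}: an isomorphism between the measure algebras
of two finite Borel measures on Polish spaces is induced by a bimeasurable, measure preserving bijection between sets of full measure.

\begin{proposition}\label{prop:composition}
	There is a bimeasurable bijection $\xi$ from a subset of full measure of $\Omega_2$ onto a subset of full measure of $\Omega_1$
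	such that $Tv = v \circ \xi$ for all $v \in X_1$. Moreover, there is a function $\rho$ between two positive constants such that
	\begin{equation}\label{eq:subst}
		\int_{\Omega_1} u = \int_{\Omega_2} (u \circ \xi) \, \rho \qquad \text{for all measurable } u \ge 0.
	\end{equation}
\end{proposition}
\begin{proof}
	Let $\mu_i$ be the measure on $\Omega_i$ with density $m_i = L_i^*\one$.
	Integrating the identity of Lemma~\ref{lem:power} over $W$ gives $\int |Tv|^q \dd\mu_2 = \int |v|^q \dd\mu_1$.
	Since $X_i$ is dense in $L^q(\mu_i)$, the operator $T$ extends to a surjective isometry from $L^q(\mu_1)$ to $L^q(\mu_2)$.
	By continuity, \eqref{eq:linear} and Lemma~\ref{lem:power} remain valid for the extension.

	Let $v = \one_E$ be an indicator function. Then
	\[
		L_2 \bigl( |Tv|^q - Tv \bigr) = L_1 \bigl( |v|^q - v \bigr) = 0.
	\]
	By (H3) we have $|Tv|^q = Tv$, and since $q>1$ this means that $Tv = \one_{\tau(E)}$ for some set $\tau(E)$.
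	The same argument applies to $T^{-1}$. So $\tau$ is a measure preserving bijection between the measure algebras of $\mu_1$ and $\mu_2$.
	If $E$ and $F$ are disjoint, then $\one_{\tau(E)} + \one_{\tau(F)} = \one_{\tau(E \cup F)}$. Hence $\tau$ preserves disjointness and disjoint unions,
	and it is an isomorphism.
	Von Neumann's theorem yields a map $\xi$ that carries $\mu_2$ to $\mu_1$ and satisfies $T\one_E = \one_E \circ \xi$.
	Then $Tv = v \circ \xi$ for all $v \in L^q(\mu_1)$, and~\eqref{eq:subst} holds with $\rho \coloneqq m_2/(m_1 \circ \xi)$.
\end{proof}

We extend $\xi$ and $\rho$ to $U_2 = \Omega_2 \cup W$ by setting $\xi(x) \coloneqq x$ and $\rho(x) \coloneqq 1$ for $x \in W$.

\begin{proposition}\label{prop:kernel}
	On $U_2 \times U_2$ and $U_2$, respectively,
	\begin{equation}\label{eq:gauge}
		K_2(x,y) = K_1\bigl(\xi(x),\xi(y)\bigr) \rho(x)\rho(y)
		\qquad\text{and}\qquad
		k_2 = (k_1 \circ \xi) \, \rho.
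	\end{equation}
\end{proposition}
\begin{proof}
	On $W \times W$ the first identity is part of Proposition~\ref{prop:window}.
	By~\eqref{eq:linear} and~\eqref{eq:subst}, for each $v \in L^q(\mu_1)$ and almost all $x \in W$,
	\[
		\int_{\Omega_2} K_2(x,y) \, v(\xi(y)) \dd y = \int_{\Omega_2} K_1(x,\xi(y)) \, \rho(y) \, v(\xi(y)) \dd y.
	\]
	Letting $v$ run through a countable dense set we obtain the first identity on $W \times \Omega_2$, and by symmetry on $\Omega_2 \times W$.
	In particular $L_1\one = L_2\one$, so that $k_1=k_2$ on $W$ by Proposition~\ref{prop:window}.

	Define $\tilde K$ on $\Omega_1 \times \Omega_1$ by $\tilde K(\xi(y),\xi(y')) \rho(y)\rho(y') = K_2(y,y')$.
	Let $v,w \in \D(\Omega_1)$ be non-negative with disjoint supports. Then $Tv \cdot Tw = 0$.
	Since $T$ is isometric, \eqref{eq:split} for the pairs $(v,-w)$ and $(Tv,-Tw)$ gives
	\[
		\iint K_1(y,y') \, b\bigl(v(y),-w(y')\bigr) = \iint \tilde K(y,y') \, b\bigl(v(y),-w(y')\bigr).
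	\]
	For $a,t \ge 0$ the function $b(a,-t) = (a+t)^p - a^p - t^p$ is non-negative and non-decreasing in each variable, and $b(1,-1) > 0$.
	Let $v$ and $w$ increase to the indicator functions of open cubes $C$ and $C'$ whose closures are disjoint and contained in $\Omega_1$.
	By monotone convergence, $\int_C\int_{C'} \tilde K = \int_C\int_{C'} K_1 < \infty$. Hence $\tilde K = K_1$,
	and the first identity is proved.

	The double integrals in the expressions~\eqref{eq:killing} for $\E_1(v)$ and $\E_2(Tv)$ therefore agree. What remains is
	$\int_{\Omega_1} k_1 |v|^p = \int_{\Omega_2} k_2 |v \circ \xi|^p$ for all $v \in \D(\Omega_1)$.
	By~\eqref{eq:subst} this gives the second identity on $\Omega_2$.
\end{proof}

\begin{corollary}\label{cor:lip}
	On $\Omega_2$, the map $\xi$ agrees almost everywhere with a bi-Lipschitz map from $\overline{\Omega}_2$ onto $\overline{\Omega}_1$.
	For this representative, $\xi(\Omega_2)$ differs from $\Omega_1$ by a null set, and $\rho = |\det \xi'|$.
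\end{corollary}
\begin{proof}
	By~\eqref{eq:gauge} and the bounds on $K_1$, $K_2$ and $\rho$ there is $C>0$ such that
	\begin{equation}\label{eq:bilip}
		C^{-1} |y-y'| \le |\xi(y)-\xi(y')| \le C |y-y'|
	\end{equation}
	for almost all pairs in $\Omega_2 \times \Omega_2$. Let $Z \subset \Omega_2$ be the set of those $y$ in the domain of $\xi$ for which~\eqref{eq:bilip}
	holds for almost all $y'$. It has full measure. Given $y,z \in Z$, we can choose $y_n \to y$ such that~\eqref{eq:bilip}
	holds for all the pairs $(y,y_n)$ and $(z,y_n)$. Then $\xi(y_n) \to \xi(y)$, so~\eqref{eq:bilip} holds for $(z,y)$.
	Thus $\xi$ is bi-Lipschitz on $Z$. Since $Z$ and $\xi(Z)$ have full measure in $\Omega_2$ and $\Omega_1$, they are dense,
	and $\xi|_Z$ extends to a bi-Lipschitz map between the closures.
	Lipschitz maps preserve null sets, which gives the second claim. The last one follows from~\eqref{eq:subst} and the area formula.
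\end{proof}

\begin{definition}\label{def:equiv}
	Two media are \emph{equivalent} with respect to $W$ if there is a bi-Lipschitz map $\xi$ from $\overline{\Omega}_2$ onto $\overline{\Omega}_1$
	with the following properties:
	\begin{enumerate}[(a)]
	\item $\xi(\Omega_2)$ differs from $\Omega_1$ by a null set;
	\item $v \mapsto v \circ \xi$, followed by extension by zero, maps $X_1$ onto $X_2$;
	\item if $\xi$ is extended to $W$ by the identity, then~\eqref{eq:gauge} holds with $\rho = |\det\xi'|$.
	\end{enumerate}
\end{definition}

We have proved the difficult half of our main result.

\begin{theorem}\label{thm:main}
	Let $N \ge 1$, $0<s<1$ and $1<p<\infty$, $p \neq 2$. Consider two media that are complete with respect to a common window $W$.
	Then $\Lambda_1 = \Lambda_2$ on $\D(W) \times \D(W)$ if and only if the media are equivalent with respect to $W$.
\end{theorem}
\begin{proof}
	If $\Lambda_1=\Lambda_2$, then the media are equivalent by Propositions~\ref{prop:iso}, \ref{prop:composition} and~\ref{prop:kernel} and Corollary~\ref{cor:lip}.
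	If they are equivalent, then~\eqref{eq:killing} and the substitution rule give $\E_2(f + v \circ \xi) = \E_1(f+v)$
	for all $f \in \D(W)$ and $v \in X_1$. Hence $Q_1=Q_2$, and Lemma~\ref{lem:DN} applies.
\end{proof}

\section{Coincidence of the Media and Counterexamples}\label{sec:coincide}

The change of variables in Theorem~\ref{thm:main} cannot be avoided in general.
Indeed, let $\xi$ be a diffeomorphism of $\R^N$ that is the identity outside a compact subset of $\Omega$.
Pulling back the measures $K \dd x \dd y$ and $V \dd x$ by $\xi$ turns a complete medium into an equivalent complete medium.
Within the class of separated media this freedom disappears.

\begin{proposition}\label{prop:identity}
	If two separated media are equivalent, then the map $\xi$ in Definition~\ref{def:equiv} is the identity.
\end{proposition}
\begin{proof}
	By~\eqref{eq:gauge} there are positive functions $d$ and $e$ such that
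	\[
		|x-\xi(y)|^2 = d(x) \, e(y) \, |x-y|^2 \qquad \text{on } W \times \Omega_2.
	\]
	So for almost every pair $(y,y')$ in $\Omega_2 \times \Omega_2$ we have
	\[
		e(y') \, |x-\xi(y)|^2 \, |x-y'|^2 = e(y) \, |x-\xi(y')|^2 \, |x-y|^2
	\]
	for almost all $x \in W$. Both sides are polynomials in $x$, so the identity holds for all $x \in \R^N$.
	For $x=y$ and $y' \neq y$ it gives $\xi(y)=y$. As $\xi$ is continuous, it is the identity.
\end{proof}

Combining this with Corollary~\ref{cor:sep} and Theorem~\ref{thm:main} we obtain the following result.
We stress that the kernels are arbitrary measurable functions on $\Omega_i \times \Omega_i$, subject only to symmetry and the two-sided bounds.

\begin{theorem}\label{thm:sep}
	Let $p \neq 2$, and consider two media that are separated with respect to a common window $W$.
	If $\Lambda_1 = \Lambda_2$ on $\D(W) \times \D(W)$, then $\Omega_1$ and $\Omega_2$ have the same closure and differ by a null set,
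	$X_1=X_2$, $K_1=K_2$ on $U_1 \times U_1$, and $k_1=k_2$ on $U_1$.
	If each $\Omega_i$ is the interior of its closure, then $\Omega_1 = \Omega_2$.
\end{theorem}

For $p=2$ the function $c$ vanishes, and the isometry may carry a weight.
The following example is built on the Liouville transformation from~\cite{Cov20}.

\begin{example}\label{ex:p2}
	For $p=2$ there are separated media with the same Dirichlet-to-Neumann map on $W$ that are not equivalent.
\end{example}
\begin{proof}
	Let $\Omega_1=\Omega_2=\Omega$, $K_1(x,y) \coloneqq |x-y|^{-\alpha}$ and $V_1 \coloneqq 1$.
	Put $\omega \coloneqq 1+\delta\eta$, where $0 \neq \eta \in \D(\Omega)$ and $\delta>0$ is small, and
	\[
		\ell(x) \coloneqq \operatorname{p.v.} \int K_1(x,y) \bigl(\omega(x)-\omega(y)\bigr) \dd y.
	\]
	Then $\|\ell\|_\infty \le C\delta$. The identity
	$(\omega u - \omega' u')^2 = \omega\omega'(u-u')^2 + (\omega-\omega')(\omega u^2 - \omega' u'^2)$ shows that
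	\[
		\E_1(\omega u) = \frac12 \iint \omega(x)\omega(y) K_1(x,y) \, |u(x)-u(y)|^2 + \int_\Omega (\omega^2+\omega\ell) u^2 + \int_W \ell u^2
	\]
	for $u \in \D(U)$, and by density for $u \in \D(W) + X$.
	Choose a ball $O$ at positive distance from $U$. Let $K_2(x,y) \coloneqq \omega(x)\omega(y)K_1(x,y)$, except that we add
	$\ell(x)/|O|$ on $W \times O$ and $\ell(y)/|O|$ on $O \times W$. Let $V_2 \coloneqq \omega^2+\omega\ell$.
	For small $\delta$ this is a separated medium, and $\E_2(u) = \E_1(\omega u)$ for $u \in \D(W)+X$.
	Multiplication by $\omega$ is bijective on $X$ and fixes $\D(W)$. So $Q_1=Q_2$.
	Since $K_1 \neq K_2$ on $W \times \Omega$, the media are not equivalent by Proposition~\ref{prop:identity}.
\end{proof}

\begin{example}\label{ex:incomplete}
	Without completeness, Theorem~\ref{thm:main} fails for every $p$.
\end{example}
\begin{proof}
	Let $\Omega$ be the unit ball, $V_1=V_2=0$, and $W$ a window with $W \cap (-W) = \emptyset$.
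	Choose balls $O,O' \subset \Omega$ such that the four sets $\pm O$ and $\pm O'$ have pairwise disjoint closures.
	Let $K_1 \coloneqq 1$ on the sets $(\pm W) \times \Omega$ and $(\pm O) \times (\pm O')$ and on their transposes, and
	$K_1(x,y) \coloneqq |x-y|^{-\alpha}$ elsewhere.
	Define $K_2$ in the same way, except that on $(\pm O) \times (\pm O')$ and the transposes it equals $3/2$ if the two signs agree and $1/2$ otherwise.

	Both functionals $v \mapsto \E_i(f+v)$ are invariant under $v \mapsto v(-\,\cdot)$, so their minimizers are even.
	They agree on even functions, so $Q_1=Q_2$.
	If the media were equivalent, then $\rho=1$ by~\eqref{eq:gauge} on $W \times \Omega$, and $K_1$ and $K_2$ would be equimeasurable on $\Omega \times \Omega$.
	But there the set $\{K_1=1\}$ has positive measure, whereas $\{K_2=1\}$ is a null set.
\end{proof}

\section{Applications}\label{sec:app}

In this section a \emph{conductivity} is a measurable function on $\R^N$ that lies between two positive constants.
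Its kernel~\eqref{eq:conductivity} is separated with respect to every window.
The first theorem solves the Calder\'on problem for the fractional $p$-Laplacian.

\begin{theorem}\label{thm:cond}
	Let $p \neq 2$. For $i=1,2$ let $(\Omega_i,K_i,V_i)$ be a medium whose kernel is given by a conductivity $\gamma_i$.
	Assume that $\Lambda_1=\Lambda_2$ on $\D(W) \times \D(W)$ for some non-empty open set $W$ that is disjoint from $\overline{\Omega}_1 \cup \overline{\Omega}_2$.
	Then $\gamma_1=\gamma_2$ on $\R^N$, the sets $\Omega_1$ and $\Omega_2$ differ by a null set, and $V_1=V_2$.
\end{theorem}
\begin{proof}
	After shrinking $W$ we may assume that it is a window for both media, so that Theorem~\ref{thm:sep} applies.
	The ratio $r \coloneqq \gamma_1/\gamma_2$ satisfies $r(x)r(y)=1$ on $U_1 \times U_1$. Hence $r=1$ on $U_1$.
	The identity $k_1=k_2$ on $W$ now reads
	\[
		\int (\gamma_1-\gamma_2)(z) \, |x-z|^{-\alpha} \dd z = 0 \qquad \text{for almost all } x \in W.
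	\]
	So $\gamma_1=\gamma_2$ on $\R^N$ by Lemma~\ref{lem:riesz}. Finally, $k_1=k_2$ on $\Omega_1$ gives $V_1=V_2$.
\end{proof}

In the next theorem sources and receivers are placed in disjoint sets, which is the situation of the counterexamples for $p=2$ in~\cite{RZ23}.

\begin{theorem}\label{thm:disjoint}
	Let $p \neq 2$. For $i=1,2$ let $(\Omega,K_i,V_i)$ be a medium whose kernel is given by a conductivity $\gamma_i$.
	Let $W$ be a window, and let $W'$ be a non-empty open set that is disjoint from $\overline{\Omega} \cup \overline{W}$.
	Assume that $\gamma_1=\gamma_2$ on $W'$ and that $\Lambda_1=\Lambda_2$ on $\D(W) \times \D(W')$.
	Then $\gamma_1=\gamma_2$ on $\Omega \cup W$. If in addition $V_1=V_2$, then $\gamma_1=\gamma_2$ on $\R^N$.
\end{theorem}
\begin{proof}
	Let $f \in \D(W)$ and $u_i \coloneqq f+v^i_f$. Since $u_i$ vanishes on $W'$, for $g \in \D(W')$ we have
	\[
		\Lambda_i(f,g) = -\int_{W'} g(x) \gamma_i(x) \int \gamma_i(y) \psi(u_i(y)) \, |x-y|^{-\alpha} \dd y \dd x.
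	\]
	Lemma~\ref{lem:riesz} gives $\gamma_1\psi(u_1) = \gamma_2\psi(u_2)$. As $f$ is arbitrary, $\gamma_1=\gamma_2$ on $W$.
	On $\Omega$ we get $v^2_f = \omega v^1_f$, where $\omega \coloneqq (\gamma_1/\gamma_2)^{1/(p-1)}$.
	By Proposition~\ref{prop:concentrate} the same relation holds between the minimizers of $\E_i + G^i_{\phi,g,\eps}$.

	Put $I\phi(y) \coloneqq \int_W \gamma_1(x)\phi(x) |x-y|^{-\alpha} \dd x$, so that $L_i^*\phi = \gamma_i I\phi$. The case $\eps=0$ gives
	\begin{equation}\label{eq:omega}
		A_2^{-1}(\gamma_2 h) = \omega \, A_1^{-1}(\gamma_1 h)
	\end{equation}
	for $h = I\phi$. By Corollary~\ref{cor:sep} these functions are dense in $L^{p'}(\Omega)$, so~\eqref{eq:omega} holds for all $h \in L^{p'}(\Omega)$.

	Now let $g \coloneqq \one$ and $\eps>0$. The Euler--Lagrange equation for the minimizer $v^i$ is $A_i v^i = \gamma_i h_i$, where
	\[
		h_i \coloneqq I\phi + \eps \, (I\one) \bigl( \psi(1-v^i) + \psi(v^i) \bigr) \in L^{p'}(\Omega).
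	\]
	By~\eqref{eq:omega} we have $A_2^{-1}(\gamma_2 h_1) = \omega v^1 = v^2 = A_2^{-1}(\gamma_2 h_2)$. Hence $h_1=h_2$. Since $I\one>0$, this means that
	\begin{equation}\label{eq:omega2}
		\psi(1-v) + \psi(v) = \psi(1-\omega v) + \psi(\omega v)
	\end{equation}
	for $v=v^1$. Letting $\eps \to 0$ and using Lemma~\ref{lem:stable}, we obtain~\eqref{eq:omega2} for $v = A_1^{-1}L_1^*\phi$, and then by density for all $v \in X$.
	Choosing $v$ equal to $1$ on an arbitrary compact subset of $\Omega$ we find that $\psi(1-\omega) + \omega^{p-1} = 1$ on $\Omega$.
	The function $t \mapsto t^{p-1}$ is strictly subadditive on $(0,\infty)$ if $p<2$, and strictly superadditive if $p>2$.
	This excludes both $0<\omega<1$ and $\omega>1$. So $\omega=1$, i.e., $\gamma_1=\gamma_2$ on $\Omega$.

	It now follows from~\eqref{eq:omega} and density that $A_1=A_2$, and hence $\E_1=\E_2$ on $X$.
	The kernels agree on $U \times U$, so $k_1=k_2$ on $\Omega$ by~\eqref{eq:killing}.
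	If $V_1=V_2$, then Lemma~\ref{lem:riesz} with $O \coloneqq \Omega$ gives $\gamma_1=\gamma_2$ on $\R^N$.
\end{proof}

We close with an approximation theorem that is implicit in Section~\ref{sec:data}.
For the linear fractional Laplacian, results of this kind are due to Dipierro, Savin and Valdinoci~\cite{DSV17}
and to Ghosh, Salo and Uhlmann~\cite{GSU20}.

\begin{theorem}
	Let $1<p<\infty$, and consider a medium that is complete with respect to a window $W$.
	Then the interior parts $v_f$ of the solutions with exterior data $f \in \D(W)$ are dense in $X$.
\end{theorem}
\begin{proof}
	By Proposition~\ref{prop:concentrate} with $\eps=0$, their closure contains $A^{-1}L^*\phi$ for every $\phi \in L^\infty(W)$.
	The functionals $L^*\phi$ are dense in $X^*$, and $A$ is a homeomorphism.
\end{proof}

\end{document}
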